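\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\hg}{\hat g}
\newcommand{\hf}{\hat f}
\newcommand{\Lie}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\title{Classification of ancient Ricci flows with\\ asymptotically conical tangent flows}
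\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the ancient Ricci flows that have a given asymptotically conical (AC) Ricci shrinker as one of their tangent flows at infinity. The tangent flow is unique, and the rescaled flow converges to it on the whole manifold. Up to isometry, the flows correspond to the backward convergent orbits of a finite-dimensional vector field, modulo the symmetries of the shrinker. The results hold in every dimension, with no stability, integrability or Type~I assumption. In particular, the FIK shrinker and its time translates are the only ancient flows with FIK tangent flow at infinity.
\end{abstract}

\tableofcontents

\section{Introduction}

Blow-up limits of the Ricci flow are ancient solutions. By Bamler's theory \cite{Bam1,Bam2}, the blow-downs of a noncollapsed ancient solution, called its tangent flows at infinity, are generated by possibly singular Ricci shrinkers,
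\[
 \Ric_g+\nabla_g^2f=\tfrac12g .
\]
Describing the regions of high curvature therefore involves two problems. One is to find the shrinkers. The other is to find all ancient flows that come out of a given shrinker.

For compact shrinkers the second problem has been solved. Kr\"oncke \cite{Kr} constructed an ancient flow from every compact shrinker that does not locally maximize the entropy. Chan--Ma--Zhang \cite{CMZ} proved uniqueness of closed smooth tangent flows. Following work of Choi--Lai on exponentially convergent solutions, Li \cite{Li} parametrized the ancient flows with a smooth compact tangent shrinker, and proposed the extension to noncompact shrinkers as a further problem. For cylinders, see Bamler--Lai \cite{BL}. Related results for mean curvature flow are due to Choi--Mantoulidis \cite{CM} and, for flows on one side of an AC self-shrinker, to Chodosh--Choi--Mantoulidis--Schulze \cite{CCMS}.

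Asymptotically conical shrinkers, such as the examples of Feldman--Ilmanen--Knopf (FIK) \cite{FIK}, model isolated singularities. Stolarski \cite{St} showed that they occur in closed flows. Li--Yan--Zhang \cite{LYZ1} developed weighted elliptic theory on them and proved rigidity when there are no infinitesimal deformations. In \cite{LYZ2} they proved a \L ojasiewicz inequality and uniqueness of AC tangent flows at the first singular time of a closed flow. Kim--Ozuch \cite{KO} proved dynamical stability of the four-dimensional FIK shrinker, using the spectral computation of Naff--Ozuch \cite{NO}. These results concern shrinkers themselves, or flows that converge to them forward in time.

This paper solves the second problem for every smooth AC shrinker. Fix a complete non-Gaussian AC shrinker $(M^n,\hg,\hf)$, whose link may be disconnected. Its isometry group $G$ is compact. The operator
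\[
 L=\Delta_{\hf}+2\Rm_{\hg}
\]
has discrete spectrum on the weighted divergence free symmetric two-tensors. Let $H_0$ be its kernel there; this is the space $\operatorname{ISD}$ of \cite{LYZ1}. Let $H_+$ be the sum of its positive eigenspaces there. Both spaces are finite-dimensional, and $\Ric_{\hg}\in H_+$. Write $\Pi$ for the Gaussian orthogonal projection onto $H_+\oplus H_0$.

By an \emph{ancient flow} we mean a complete connected Ricci flow $(N,g(t))$, $-\infty<t<T$, with bounded curvature on compact time intervals and bounded Nash entropy. It \emph{emerges from} $\hg$ if one of its tangent flows at infinity is generated by $(M,\hg,\hf)$. Two flows are isometric if one diffeomorphism identifies them for all $t\ll0$. We set $\tau=-\log(-t)$, and $\rho$ denotes a weight comparable to $1+d_{\hg}(p,\cdot)$.

\begin{Theorem}[Uniqueness at infinity]\label{thm:unique}
Suppose that $(N,g(t))$ emerges from $\hg$. For $t\ll0$ there are diffeomorphisms $\Psi_t:M\to N$ such that, for every $k\ge0$,
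\[
 \sup_M\rho^k\bigl|\nabla_{\hg}^k\bigl(|t|^{-1}\Psi_t^*g(t)-\hg\bigr)\bigr|\longrightarrow0
 \qquad\text{as }t\to-\infty .
\]
Every tangent flow at infinity is generated by $(M,\hg,\hf)$, and every time slice is asymptotic to the cone of $\hg$.
\end{Theorem}

To state the classification, we use the \emph{reduced entropy} $\cF$. It is a $G$-invariant real-analytic function near $0\in H_0$, obtained by evaluating Perelman's functional on a Lyapunov--Schmidt family; see Proposition~\ref{prop:reduction}. For a Lipschitz vector field vanishing at $0$, the \emph{unstable set} consists of the points whose orbits tend to $0$ as $\tau\to-\infty$.

\begin{Theorem}[Classification]\label{thm:class}
There are a ball $\mathbb B\subset H_+\oplus H_0$ centered at $0$, a map $\Theta$ from $\mathbb B$ to smooth symmetric two-tensors, and a Lipschitz vector field $V$ on $H_+\oplus H_0$ with the following properties. Both $\Theta$ and $V$ are $G$-equivariant and vanish at $0$. The map $\Theta$ is Lipschitz into $H^1_{\hf}$, and $\Pi\Theta=\mathrm{id}$. Let $\cU$ be the unstable set of $V$, and let $x(\tau)$ be the orbit with $x(0)=x$.
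\begin{enumerate}
\item Each $x\in\cU$ determines an ancient flow $g_x$ emerging from $\hg$ such that $|t|^{-1}g_x(t)$ is isometric to $\hg+\Theta(x(\tau))$ for $t\ll0$.
\item Every ancient flow emerging from $\hg$ is isometric to some $g_x$. The flows $g_x$ and $g_y$ are isometric if and only if $y\in Gx$. Parabolic rescaling corresponds to the flow of $V$.
\item The set $\cU$ is equivariantly homeomorphic to $H_+\times\cC$. Here $\cC$ is the unstable set of a Lipschitz vector field $V_0$ on $H_0$ that satisfies $|V_0-2\nabla\cF|\le\frac12|V_0|$ near $0$. Moreover, $\cC=\{0\}$ if and only if $\cF$ has a local maximum at $0$.
\end{enumerate}
In particular, if $H_0=0$, or more generally if $\cF$ has a local maximum at $0$, the ancient flows emerging from $\hg$ are parametrized by $H_+/G$.
\end{Theorem}

The time translates of the self-similar flow always emerge from $\hg$. The theorem determines when there are no others.

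\begin{Corollary}[Liouville theorem]\label{cor:liouville}
Every ancient flow emerging from $\hg$ is a time translate of its self-similar flow if and only if $H_+=\mathbb R\,\Ric_{\hg}$ and $\cF$ has a local maximum at $0$. This holds for the four-dimensional FIK shrinker.
\end{Corollary}

The proof uses one gauge for both the stationary and the parabolic equation. We add compactly supported vector fields of finite rank to the DeTurck field. One of them damps all nondecaying gauge modes. The other removes the Killing part of the soliton field. Since the drift at infinity is unchanged, the analytic reduction follows from one Schauder estimate of \cite{LYZ1}. The potential is then given by Hamilton's formula $\mathrm R+|Y|^2$, where $Y$ is the total vector field, so no entropy minimizer has to be constructed. This gives a finite length estimate that tolerates the error caused by cutting off the flow. A cone condition puts all small ancient solutions on one finite-dimensional graph, and it also shows that the gauge is unique modulo $G$.

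Several ingredients are borrowed. The reduction and the length estimate follow L.~Simon \cite{LS}. Analytic reductions at AC shrinkers were obtained in \cite{CS,LYZ2}, and compactly supported multipliers are used for mean curvature flow in \cite{OAI}. Bamler--Chen \cite{BC} study expanders in DeTurck gauge and recover the gradient condition afterwards. The cone condition is of the type used by Merle--Zaag \cite{MZ}. The topological shooting argument and the gluing across a conical annulus follow \cite{St,KO}.

We do not treat singular tangent flows or shrinkers with nonconical ends, and we do not determine the forward behavior of the flows $g_x$.

Section~\ref{sec:prelim} states the results that we quote. Section~\ref{sec:gauge} constructs the gauge and the reduced entropy. Section~\ref{sec:parabolic} proves the parabolic estimates, and Section~\ref{sec:manifold} constructs the invariant manifold. The main results are proved in Section~\ref{sec:proofs}.

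\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions and weighted analysis}

Unmarked derivatives and norms refer to $\hg$. We normalize $\dd\hat\nu=(4\pi)^{-n/2}e^{-\hf}\dd V_{\hg}$ to have mass one, and set
\[
 X=\nabla\hf,\qquad F=\mathrm R_{\hg}+|X|^2,\qquad \rho=2\sqrt{1+F}.
\]
Then $F-\hf$ is constant. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2=L^2(\hat\nu)$, and $H^k$ for the Gaussian Sobolev spaces. The norm $C^m$ is unweighted. The space $C^{k,\alpha}_\beta$ is the conically weighted H\"older space of \cite[Definition~3.9]{LYZ1}; its elements satisfy $|\nabla^ju|=O(\rho^{\beta-j})$. Put
\[
 \Delta_f=\Delta-\nabla_X,\qquad \delta_f=\operatorname{div}-\iota_X,\qquad \delta^*=-\Sym\nabla .
\]

We recall from \cite[\S\,2.3 and \S\,6.5]{LYZ1} that $\mathrm R_{\hg}>0$, that $|\nabla^k\Rm|\le C_k\rho^{-2-k}$, and that $\operatorname{inj}\ge c\rho$. On the end there are cone coordinates with $X=\frac r2\partial_r$. The self-similar flow $\hg(t)$, with $\hg(-1)=\hg$, extends smoothly to $t=0$ there.

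There are no nonzero parallel one-forms, so $\hf$ is the only normalized potential of $\hg$. Hence $G$ preserves $\hf$ and is compact. Its Lie algebra $\mathfrak g$ is the space of Killing fields, and $K\hf=0$ for $K\in\mathfrak g$.

\begin{Proposition}[{\cite[Lemmas 3.1, 3.2 and Propositions 3.3, 3.6, 3.7, 4.10]{LYZ1}}]\label{prop:LYZ}
On tensor bundles over $M$ the following hold.
\begin{enumerate}
\item $\|\rho u\|\le C\|u\|_{H^1}$, and $H^1\subset L^2$ is compact. The operator $\Delta_f$ is self-adjoint with domain $H^2$, and $\|u\|_{H^2}\le C(\|\Delta_fu\|+\|u\|)$.
\item Let $\phi\in C^{k,\alpha}_{-2}$ be an endomorphism and $\lambda\in\mathbb R$. If $u\in L^2$ and $q=(\Delta_f+\phi-\lambda)u\in C^{k,\alpha}_{-2\lambda-2}$, then
\[
 \|u\|_{C^{k+2,\alpha}_{-2\lambda}}\le C\bigl(\|u\|+\|q\|_{C^{k,\alpha}_{-2\lambda-2}}\bigr).
\]
\item On one-forms, $\mathcal P=\delta_f\delta^*=-\frac12(\Delta_f+\dd\delta_f+\frac12)$ has $L^2$ kernel $\mathfrak g$. It is an isomorphism from $H^2\cap\mathfrak g^\perp$ to $L^2\cap\mathfrak g^\perp$.
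\end{enumerate}
\end{Proposition}

Let $\cS=\ker\delta_f\subset L^2(S^2T^*M)$. Its complement $\cS^\perp$ is the closure of the tensors $\Lie_\xi\hg$ with $\xi\in H^1$. The identity $\delta_fL=(\Delta_f+\frac12)\delta_f$, see \cite{CoM}, shows that the resolvent of $L$ preserves $\cS$. By self-adjointness it preserves $\cS^\perp$ as well.

Put $H_-=(H_+\oplus H_0)^\perp$, which contains $\cS^\perp$. We write $u_+,u_0,u_-$ for the components of $u$, and $\Pi_0$ for the projection onto $H_0$. By Proposition~\ref{prop:LYZ}(ii), the elements of $H_+\oplus H_0$ lie in every $C^{k,\alpha}_0$.

\subsection{Ancient flows}\label{sec:ancient}

Let $\dd\nu_t=(4\pi(t_0-t))^{-n/2}e^{-f}\dd V_{g(t)}$ be a conjugate heat kernel of an ancient flow, based at $(x_0,t_0)$. Its Perelman entropy has derivative
\begin{equation}\label{eq:monotone}
 2(t_0-t)\int_N\Bigl|\Ric+\nabla^2f-\frac{g}{2(t_0-t)}\Bigr|^2\dd\nu_t ;
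\end{equation}
see \cite{Pe,CTY,Bam1}. The Nash entropy is a time average of this monotone quantity, so one is bounded exactly when the other is.

Convergence to a smooth tangent flow is smooth, for both the metrics and the kernels \cite{Bam2}. Thus, if the flow emerges from $\hg$, there are times $t_j\to-\infty$ and embeddings $\iota_j$ of an exhaustion of $M$ into $N$ with
\begin{equation}\label{eq:emerge}
 |t_j|^{-1}\iota_j^*g(t_j)\to\hg,\qquad \iota_j^*\nu_{t_j}\to\hat\nu
 \qquad\text{in }C^\infty_{\mathrm{loc}} .
\end{equation}

We use the following consequence of \eqref{eq:monotone}.

\begin{Lemma}\label{lem:soliton}
Suppose that translates in $\tau$ of $|t|^{-1}g(t)$, along times tending to $-\infty$, converge locally smoothly on a connected manifold over an open time interval. Suppose also that the $\nu_t$-mass of a fixed compact set stays bounded below. Then a subsequence of the kernels converges to a positive density whose potential satisfies $\Ric+\nabla^2f=\frac12g$ at every time.
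\end{Lemma}
\begin{proof}
The densities solve linear parabolic equations and have mass at most one, so a subsequence converges locally smoothly. The limit is positive by the strong maximum principle. The integral of \eqref{eq:monotone} over the corresponding time intervals tends to zero, and $(t_0-t)/|t|\to1$.
\end{proof}

We also use pseudolocality in the following form \cite{Pe,CTY,Lu}. For $v>0$ there is $\epsilon(n,v)>0$ with this property. Suppose that a complete flow, with bounded curvature on compact time intervals, initially satisfies $|\Rm|\le r^{-2}$ on a ball $B(x,r)$ of volume at least $vr^n$. Then $|\Rm|\le(\epsilon r)^{-2}$ on $B(x,\epsilon r)$ for a time $(\epsilon r)^2$, or until the flow ends.

\section{A stabilized gauge and the reduced entropy}\label{sec:gauge}

\subsection{The gauge}

Let $P$ be the projection onto the sum of the eigenspaces of $L|_{\cS^\perp}$ with nonnegative eigenvalue. It has finite rank.

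Every $k\in\cS^\perp\cap H^1$ equals $\delta^*\mathcal P^{-1}\delta_fk$, because the difference lies in $\cS\cap\cS^\perp$. Hence for each $h\in L^2$ there is a unique smooth field $\xi(h)\in H^2\cap\mathfrak g^\perp$ with
\[
 \Lie_{\xi(h)}\hg=(1+L)Ph .
\]
The operator $L-(1+L)P$ is negative definite on $H_-$.

Let $\chi$ be a compactly supported cutoff that depends only on $F$, equals one on a large set, and satisfies $|\nabla\chi|\le1$. Put
\[
 Bh=\Lie_{\chi\xi(h)}\hg,\qquad A=L-B .
\]
The operator $B$ vanishes on $\cS$ and has range in $\cS^\perp$. Thus $A$ preserves the splitting $H_+\oplus H_0\oplus H_-$, and it equals $L$ on the first two summands.

As $\chi\to1$, we have $B\to(1+L)P$ in norm and $\Lie_{\chi K}\hg\to0$ in $L^2$ for $K\in\mathfrak g$. So for $\chi$ close enough to $1$,
\begin{equation}\label{eq:coercive}
 \langle Aw,w\rangle\le-c\|w\|^2\quad(w\in H_-\cap H^2),\qquad
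 \langle\chi x,x\rangle\ge\tfrac12\|x\|^2\quad(x\in H_+\oplus H_0),
\end{equation}
with $c$ independent of $\chi$. By the Fredholm alternative, $A:H^2\cap H_0^\perp\to H_0^\perp$ is an isomorphism.

For $g=\hg+h$ and $\kappa\in\mathfrak g$, define
\begin{equation}\label{eq:Y}
 W^k=g^{ij}(\Gamma^k_{ij}-\hat\Gamma^k_{ij}),\qquad Z=\chi(\xi(h)+\kappa),\qquad Y=X-W+Z,
\end{equation}
and
\[
 E(h,\kappa)=g-2\Ric_g-\Lie_Yg .
\]
DeTurck's computation and the soliton equation give
\begin{equation}\label{eq:E}
\begin{aligned}
 E(h,\kappa)&=Ah+Q(h)-\Lie_{\chi\xi(h)}h-\Lie_{\chi\kappa}g,\\
 Q(h)&=(g^{ab}-\hg^{ab})\nabla_a\nabla_bh+g^{-1}*g^{-1}*\nabla h*\nabla h+g^{-1}*\Rm*h*h .
\end{aligned}
\end{equation}
All these constructions are $G$-equivariant.

\subsection{The reduced entropy}

\begin{Proposition}\label{prop:reduction}
Fix $\chi$ sufficiently close to $1$. Near $0\in H_0$ there are $G$-equivariant analytic maps
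\[
 a\longmapsto h_a\in C^{10,\alpha}_0,\qquad a\longmapsto\kappa(a)\in\mathfrak g,\qquad a\longmapsto v(a)\in H_0,
\]
with $h_a-a,\ \kappa(a),\ v(a)=O(|a|^2)$, such that
\begin{equation}\label{eq:LS}
 E(h_a,\kappa(a))=\chi v(a),\qquad \Pi_0h_a=a .
\end{equation}
Put $g=\hg+h_a$ and $f=\mathrm R_g+|Y|_g^2+c(a)$, where $c(a)$ makes $\dd\nu=(4\pi)^{-n/2}e^{-f}\dd V_g$ a probability measure. Then
\[
 \cF(a):=\int_M\bigl(\mathrm R_g+|\dd f|_g^2+f-n\bigr)\dd\nu
\]
is analytic and $G$-invariant, and
\begin{equation}\label{eq:gradient}
 |2\nabla\cF(a)-\Pi_0(\chi v(a))|\le C|a|\,|v(a)| .
\end{equation}
\end{Proposition}

\begin{proof}
\emph{Step 1: the family.} Given $a\in H_0$ and $q\in C^{8,\alpha}_{-2}$, consider the linear system $Ah-\chi v=q$, $\Pi_0h=a$. Its $H_0$-component determines $v$, by \eqref{eq:coercive}, and there is then a unique solution $h\in H^2$. Since $Lh=q+\chi v+Bh\in C^{8,\alpha}_{-2}$, Proposition~\ref{prop:LYZ}(ii) bounds $h$ in $C^{10,\alpha}_0$.

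The terms after $Ah$ in \eqref{eq:E} are analytic from a neighborhood of zero in $C^{10,\alpha}_0\times\mathfrak g$ to $C^{8,\alpha}_{-2}$. The implicit function theorem therefore solves $E(h,\kappa)=\chi v$, $\Pi_0h=a$ analytically in $(a,\kappa)$.

We determine $\kappa$ by the analytic equations
\begin{equation}\label{eq:balance}
 \int_M\hg(Z,K)\,\dd\nu=0\qquad\text{for all }K\in\mathfrak g .
\end{equation}
Their linearization in $\kappa$ at zero is $\langle\chi(\xi(\dot h)+\kappa),K\rangle$, where $\dot h=A^{-1}\Lie_{\chi\kappa}\hg$. As $\chi\to1$ this tends to $\langle\kappa,K\rangle$. We fix $\chi$ so that it is nondegenerate, and solve for $\kappa=\kappa(a)$.

For $b\in H_0$ we have $Ab=0$ and $\xi(b)=0$. Hence the derivative of $(h_a,\kappa,v)$ at zero in the direction $b$ is $(b,0,0)$. Equivariance follows from uniqueness.

The map $a\mapsto f$ is analytic into $C^{8,\alpha}_2$, and $|f-\hf|\le C|a|\rho^2$, also for small complex $a$. The integrals defining $c(a)$ and $\cF(a)$ are thus dominated by a fixed Gaussian and are analytic.

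\emph{Step 2: $Y$ is almost a gradient.} Put $\zeta=g(Y,\cdot)-\dd f$ and $\Omega=\dd\zeta$. We claim that
\begin{equation}\label{eq:zeta}
 \|\zeta\|_{C^{3,\alpha}_1}\le C|v| .
\end{equation}
In the next two displays, derivatives and contractions use $g$. With $S=-\frac12\chi v$, equation \eqref{eq:LS} reads
\[
 \nabla_iY_j=\tfrac12g_{ij}-\Ric_{ij}+S_{ij}+\tfrac12\Omega_{ij}.
\]
Insert this into $\nabla^j\nabla_iY_j=\nabla_i\nabla^jY_j+\Ric_{ij}Y^j$, and also contract it with $Y^j$. This gives
\[
\begin{aligned}
 \nabla_i\mathrm R&=2\Ric_{ij}Y^j-\nabla^j\Omega_{ij}+2\nabla_i\tr S-2\nabla^jS_{ij},\\
 \nabla_i|Y|^2&=Y_i-2\Ric_{ij}Y^j+\Omega_{ij}Y^j+2S_{ij}Y^j .
\end{aligned}
\]
Adding these identities, and then applying $\dd$, we obtain
\begin{equation}\label{eq:Omega}
 \zeta=\dd_g^*\Omega+\iota_Y\Omega-\sigma,\qquad
 \Omega=\dd\dd_g^*\Omega+\Lie_Y\Omega-\dd\sigma .
\end{equation}
Here $\sigma$ is supported in $\operatorname{supp}\chi$, and $\|\sigma\|_{C^4}\le C|v|$.

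The field $Y-X$ has weight $-1$ and size $O(|a|)$, and $\Lie_X\Omega-\Omega=\nabla_X\Omega+\Ric_{\hg}*\Omega$. Since $\Omega$ is closed, the second equation in \eqref{eq:Omega} has the form
\[
 \Delta_f\Omega+\Rm_{\hg}*\Omega=q,\qquad
 \|q\|_{C^{2,\alpha}_{-2}}\le C|a|\,\|\Omega\|_{C^{4,\alpha}_0}+C|v| .
\]
We know that $\Omega\in C^{4,\alpha}_0$. Proposition~\ref{prop:LYZ}(ii), absorption, and the first equation in \eqref{eq:Omega} give
\[
 \|\Omega\|_{C^{4,\alpha}_0}+\|\zeta\|_{C^{3,\alpha}_1}\le C(\|\Omega\|+|v|).
\]

Next let $K\in\mathfrak g$. The $g$-divergence of the one-form $\hg(K,\cdot)$ is $-\hg(W,K)$, because its background derivative is skew. Integration by parts gives $\int\hg(W+\nabla^gf,K)\,\dd\nu=0$. Since $\hg(X,K)=0$, equation \eqref{eq:balance} yields
\begin{equation}\label{eq:orth}
 \int_M\hg(\zeta^{\sharp_g},K)\,\dd\nu=0 .
\end{equation}

If \eqref{eq:zeta} failed, there would be $a_i\to0$ with $\|\Omega_i\|>i|v(a_i)|$. A subsequence of $\zeta_i/\|\Omega_i\|$ would converge locally to some $\zeta\in C^3_1$. By dominated convergence, \eqref{eq:Omega} and \eqref{eq:orth},
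\[
 \|\dd\zeta\|=1,\qquad \zeta=-\delta_f\dd\zeta,\qquad \zeta\perp\mathfrak g .
\]
Then $\delta_f\zeta=0$. The identity $\delta_f\dd\zeta=\Delta_f\zeta-\dd\delta_f\zeta-\frac12\zeta$ now gives $\mathcal P\zeta=0$. Thus $\zeta\in\mathfrak g\cap\mathfrak g^\perp=0$, a contradiction.

\emph{Step 3: the gradient.} Let $\Phi=\frac12g-\Ric_g-\nabla_g^2f$. Then
\[
 \Phi=\tfrac12\chi v+\Sym\nabla^g\zeta=O(|v|).
\]
The definition of $f$ gives
\[
 2\Delta_gf-|\dd f|_g^2+\mathrm R_g+f=\text{const}+\mathfrak h,\qquad
 \mathfrak h=-2\tr_g\Phi+|Y|_g^2-|\dd f|_g^2=O(|v|\rho^2).
\]
Let a dot denote the derivative in a unit direction $b\in H_0$. Perelman's first variation formula is
\[
 \dot\cF=\int_M\langle\Phi,\dot g\rangle_g\,\dd\nu+\int_M\mathfrak h\,\bigl(\tfrac12\tr_g\dot g-\dot f\bigr)\dd\nu .
\]

At $a=0$ we have $\dot g=b$ and $\dot Z=0$, while $\dot\zeta=0$ by \eqref{eq:zeta}. Therefore
\[
 \dd\dot f=b(X,\cdot)-\dot W=-\delta_fb+\tfrac12\dd\tr b=\tfrac12\dd\tr b ,
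\]
and the normalization gives $\dot f=\frac12\tr b$. For small $a$ it follows that $|\frac12\tr_g\dot g-\dot f|\le C|a|\rho^2$. Hence the second integral is $O(|a||v|)$.

Replacing $g,\dot g,\nu$ by $\hg,b,\hat\nu$ changes the first integral by $O(|a||v|)$. Finally, $\langle\Sym\nabla\zeta,b\rangle=0$ because $b\in\cS$. Thus $\dot\cF=\frac12\langle\chi v,b\rangle+O(|a||v|)$, which is \eqref{eq:gradient}.
\end{proof}

From now on we take $\kappa=\kappa(\Pi_0h)$ in \eqref{eq:Y}, and write
\[
 E(h)=E(h,\kappa(\Pi_0h))=Ah+N(h).
\]
If $h$ and $h'$ have $C^2$ norm at most a small number $\eta$, then
\begin{equation}\label{eq:Lip}
 \|N(h)-N(h')\|\le C\eta\|h-h'\|_{H^2},\qquad
 |\Pi N(h)-\Pi N(h')|\le C\eta\|h-h'\|_{H^1}.
\end{equation}
The first bound follows from \eqref{eq:E} and $\kappa(a)=O(|a|^2)$. For the second, integrate the second-order term by parts.

\begin{Corollary}\label{cor:gradient}
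If $\|h\|_{C^2}\le\eta$ is small, then
\[
 |2\nabla\cF(\Pi_0h)-\Pi_0E(h)|\le C\eta\|E(h)\| .
\]
\end{Corollary}
\begin{proof}
Put $a=\Pi_0h$ and $w=h-h_a\perp H_0$. Then
\[
 Aw=E(h)-\chi v-N(h)+N(h_a).
\]
By \eqref{eq:Lip} and absorption, $\|w\|_{H^2}\le C(\|E(h)\|+|v|)$. Projecting the same equation onto $H_0$ gives
\[
 |\Pi_0E(h)-\Pi_0(\chi v)|\le C\eta(\|E(h)\|+|v|).
\]
By \eqref{eq:coercive}, this implies $|v|\le C\|E(h)\|$. Now apply \eqref{eq:gradient}.
\end{proof}

\section{Parabolic estimates}\label{sec:parabolic}

The rescaled Ricci flow in the stabilized gauge is
\begin{equation}\label{eq:flow}
 \partial_\tau h=E(h).
\end{equation}
If $h$ solves \eqref{eq:flow} and $\partial_\tau\varphi_\tau=Y\circ\varphi_\tau$, then $|t|\varphi_\tau^*(\hg+h)$ is a Ricci flow.

We need two perturbations of this equation. Fix a smooth function $\psi:\mathbb R\to[0,1]$ that vanishes on $(-\infty,1]$ and equals one on $[2,\infty)$. For small $\delta>0$ put
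\[
 T_\delta(h)=\sqrt\delta\,\psi(|\Pi h|/\delta)\,\chi\Pi h,
\]
and put $T_0=0$. The map $T_\delta$ is Lipschitz on $L^2$ with constant $C\sqrt\delta$. Consider
\begin{equation}\label{eq:forced}
 \partial_\tau h=E(h)+T_\delta(h)+\mathsf e .
\end{equation}
On an interval $[0,T]$ we measure the error $\mathsf e$ by
\[
 b_m=\sup_{M\times[0,T]}e^{\tau}\sum_{k\le m}\bigl(|\nabla_g^k\mathsf e|_g+|\nabla_g^k(\partial_\tau+\Lie_Y)\mathsf e|_g\bigr).
\]

Solutions are understood to be smooth, with bounded spatial derivatives on compact time intervals. On such an interval, pulling back by the flow of $X$ removes the unbounded drift. The result is a Ricci--DeTurck system on a background of bounded geometry. The terms containing $Z$ and $T_\delta$ are of lower order and compactly supported, and their coefficients depend smoothly on finitely many integrals of $h$. The usual contraction argument therefore gives short-time existence and continuous dependence, as in \cite{Shi,CZ}.

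\subsection{Pointwise estimates}

\begin{Lemma}\label{lem:pointwise}
There is $\eta_0>0$ such that the following holds for every $m\ge1$ and every solution of \eqref{eq:forced} with $|h|\le\eta_0$.
\begin{enumerate}
\item On $[0,T]$, suppose that $D_m:=\|h(0)\|_{C^{m+2}}+b_{m+2}\le1$. Then
\[
 \sup_\tau\|h\|_{C^m}\le C_m\bigl(D_m+\sup_\tau\|h\|\bigr),
\]
where $C_m$ is independent of $T$.
\item On $(-\infty,0]$, with $\mathsf e=0$, we have $\sup_\tau\|h\|_{C^m_0}\le C_m\sup_\tau\|h\|$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The local estimates for $C^0$-small Ricci--DeTurck solutions \cite{Shi,MS} bound the derivatives of $h$ on unit parabolic balls. We may then regard the equation as a linear system and apply Schauder estimates. This gives
\begin{equation}\label{eq:smoothing}
 \sup\|h\|_{C^m}\le C_m(D_m+\sup|h|),
\end{equation}
where $D_m=0$ in the ancient case.

Let $\mathcal D=\partial_\tau-g^{ab}\nabla_a\nabla_b+\nabla_X$. For small $\eta_0$, the negative gradient term absorbs $h*\nabla h*\nabla h$. Outside $\operatorname{supp}\chi$ we get
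\[
 \mathcal D|h|^2\le(C\rho^{-2}+e^{-\tau})|h|^2+Cb_0^2e^{-\tau}.
\]
Thus $y=\exp(e^{-\tau})(|h|^2+Cb_0^2)$ satisfies $\mathcal Dy\le C\rho^{-2}y$. In the ancient case the same inequality holds for $y=|h|^2$.

Since $X\rho=\rho/2+O(\rho^{-1})$, the functions $2-\rho^{-1}$ and $e^{-\tau/4}\rho$ are positive supersolutions of $\mathcal D-C\rho^{-2}$ outside a compact set $M_0\supset\operatorname{supp}\chi$. Compare $y$ with a multiple of the first function plus $\epsilon$ times the second. The second is unbounded at spatial infinity and as $\tau\to-\infty$. Letting $\epsilon\to0$ gives
\[
 \sup|h|\le C\bigl(D_1+\sup\nolimits_{M_0}|h|\bigr),
\]
where the suprema are also over time. For every $s>0$ we have $\sup_{M_0}|h|\le s\sup|\nabla h|+C_s\sup\|h\|$. Use \eqref{eq:smoothing} and absorb. This proves (i), and also the unweighted version of (ii).

To insert the weights, normalize the time under consideration to $t=-1$, and undo the rescaling and the flow of $X$. Let $x$ be far out on the end and let $c$ be small. On
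\begin{equation}\label{eq:parball}
 B(x,c\rho(x))\times[-c^2\rho(x)^2,-1]
\end{equation}
the compactly supported terms vanish. The solution there is a Ricci--DeTurck flow relative to $\hg(t)$, which has bounded geometry at scale $\rho(x)$. The local estimates at this scale give $|\nabla^kh|(x)\le C_k\rho(x)^{-k}\sup|h|$.
\end{proof}

\subsection{The cone condition}

For a large constant $\Lambda$, the energy $\cE(w)=\langle(\Lambda-L)w,w\rangle$ is equivalent to $\|w\|_{H^1}^2$. Suppose that $\partial_\tau u=Au+q$, and put $w=u_-$. Then
\[
 \tfrac{\dd}{\dd\tau}\cE(w)=2\Lambda\langle w,Aw\rangle-2\|Lw\|^2+2\langle Lw,Bw\rangle+2\langle(\Lambda-L)w,q\rangle .
\]
Fix $\Lambda$ large. By \eqref{eq:coercive} and Proposition~\ref{prop:LYZ}(i),
\begin{equation}\label{eq:energy}
 \tfrac{\dd}{\dd\tau}\cE(u_-)\le-c\|u_-\|_{H^2}^2+C\|q\|^2 .
\end{equation}

\begin{Lemma}\label{lem:cone}
Let $h,h'$ solve \eqref{eq:forced} with $\mathsf e=0$ and with $C^2$ norms at most $\eta$. Suppose that $\ell=\eta+\sqrt\delta$ is small, and put $u=h-h'$. Then the inequality
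\begin{equation}\label{eq:cone}
 \cE(u_-)\le\ell\,|\Pi u|^2
\end{equation}
is preserved forward in time. If both solutions are ancient, it holds at all times, and $|\partial_\tau\Pi u-L\Pi u|\le C\ell|\Pi u|$.
\end{Lemma}
\begin{proof}
We have $\partial_\tau u=Au+q$ with $\|q\|\le C\ell\|u\|_{H^2}$. Since $L\ge0$ on $H_+\oplus H_0$, we also have $\frac{\dd}{\dd\tau}|\Pi u|^2\ge-2|\Pi u|\,\|q\|$. For $y=\cE(u_-)-\ell|\Pi u|^2$, estimate \eqref{eq:energy} gives
\[
 y'\le-c\|u_-\|_{H^2}^2+C\ell^2\bigl(\|u_-\|_{H^2}^2+|\Pi u|^2\bigr)\le-c'y .
\]
Thus $e^{c'\tau}y$ is nonincreasing. For ancient solutions $y$ is bounded, so $y\le0$. The last assertion follows from \eqref{eq:cone} and the second bound in \eqref{eq:Lip}.
\end{proof}

\subsection{Finite length}

By the \L ojasiewicz inequality there is $\theta\in(0,\frac12]$ such that, near $0$,
\begin{equation}\label{eq:Loj}
 |\cF(a)-\cF(0)|^{1-\theta}\le C|\nabla\cF(a)| .
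\end{equation}

\begin{Proposition}\label{prop:length}
Let $h$ solve \eqref{eq:forced} on $[0,T]$ with $\delta=0$. Suppose that $\|h\|_{C^4}+b_2\le\eta$, where $\eta$ is small. Put $u=\partial_\tau h$ and $\beta=b_2e^{-\tau}$. For a suitable constant $C_1$, the function
\[
 \cJ=\cF(\Pi_0h)-\cF(0)+\|u_+\|^2-\cE(u_-)-C_1\beta^2
\]
and the speed $\mathsf s=\|u\|_{H^2}+\beta$ satisfy
\begin{equation}\label{eq:J}
 \cJ'\ge c\,\mathsf s^2,\qquad |\cJ|^{1-\theta}\le C\mathsf s .
\end{equation}
Consequently, with $C$ independent of $T$,
\begin{equation}\label{eq:length}
 \|h(T)-h(0)\|\le C\bigl(|\cJ(0)|^\theta+|\cJ(T)|^\theta\bigr).
\end{equation}
\end{Proposition}
\begin{proof}
Differentiating the equation gives $\partial_\tau u=Au+q$ with $q=\mathrm DN(h)u+\partial_\tau\mathsf e$. Since $|Y|\le C\rho$ and $|\nabla Y|\le C$, we have $\|\partial_\tau\mathsf e\|\le C\beta$. Thus $\|q\|\le C\eta\|u\|_{H^2}+C\beta$.

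Corollary~\ref{cor:gradient}, with $E(h)=u-\mathsf e$, gives
\begin{equation}\label{eq:u0}
 |2\nabla\cF(\Pi_0h)-u_0|\le C\eta\|u\|+C\beta .
\end{equation}
Together with \eqref{eq:energy} and the positivity of $L$ on $H_+$, this yields
\[
\begin{aligned}
 \tfrac{\dd}{\dd\tau}\cF(\Pi_0h)&\ge c\|u_0\|^2-C\eta^2\|u\|_{H^2}^2-C\beta^2,\\
 \tfrac{\dd}{\dd\tau}\|u_+\|^2&\ge c\|u_+\|^2-C\eta^2\|u\|_{H^2}^2-C\beta^2,\\
 -\tfrac{\dd}{\dd\tau}\cE(u_-)&\ge c\|u_-\|_{H^2}^2-C\eta^2\|u\|_{H^2}^2-C\beta^2 .
\end{aligned}
\]
Add these inequalities and use $(\beta^2)'=-2\beta^2$. For $C_1$ large and $\eta$ small, we obtain the first inequality in \eqref{eq:J}.

The second follows from \eqref{eq:Loj} and \eqref{eq:u0}, since $\mathsf s$ is bounded and $\theta\le\frac12$.

Where $\cJ\ne0$, the monotone function $\operatorname{sgn}(\cJ)|\cJ|^\theta$ has derivative at least $c\,\mathsf s$. On an interval where $\cJ=0$ we have $\mathsf s=0$. Integration proves \eqref{eq:length}.
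\end{proof}

For solutions of \eqref{eq:flow} we have $\beta=0$ and $u=E(h)$. In that case $\cJ$ is a $G$-invariant function of $h$.

\section{The invariant manifold}\label{sec:manifold}

\begin{Proposition}\label{prop:manifold}
Fix $\delta>0$ sufficiently small, and let $\mathbb B=\{|x|<\delta\}\subset H_+\oplus H_0$. There is an equivariant map $\Theta$ on $\overline{\mathbb B}$, Lipschitz into $H^1$, with $\Pi\Theta=\mathrm{id}$, $\Theta(0)=0$, and $\|\Theta(x)\|_{C^m_0}\le C_m\delta$. It has the following properties.
\begin{enumerate}
\item $\Pi E(\Theta(x))=Lx+\mathsf n(x)$, where $\mathsf n$ has Lipschitz constant at most $C\sqrt\delta$. Moreover, $\|E(\Theta(x))\|\le2|\Pi E(\Theta(x))|$.
\item If $x(\tau)\in\mathbb B$ solves $\dot x=Lx+\mathsf n(x)$ on $(-\infty,\tau_0]$, then $\Theta(x(\tau))$ solves \eqref{eq:flow}.
\item Every ancient solution of \eqref{eq:flow} with sufficiently small $C^0$ norm arises in this way.
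\end{enumerate}
\end{Proposition}
\begin{proof}
Consider \eqref{eq:forced} with this $\delta$ and $\mathsf e=0$. Prescribe $h(-j)=p$, where $p\in H_+\oplus H_0$ and $|p|\le2\delta$.

While $h$ is small in $C^2$ and $|\Pi h|\le2\delta$, Lemma~\ref{lem:cone} with $h'=0$ gives $\|h\|\le C\delta$. Lemma~\ref{lem:pointwise} then gives $\|h\|_{C^2}\le C\delta$, which improves the smallness assumption. The solution therefore exists as long as $|\Pi h|\le2\delta$. When $|\Pi h|=2\delta$, \eqref{eq:coercive} gives
\[
 \tfrac{\dd}{\dd\tau}|\Pi h|^2\ge\sqrt\delta\,|\Pi h|^2-C\delta^3>0 .
\]

Stop the solution when it first reaches this sphere, or at time $0$. The final value of $\Pi h$ depends continuously on $p$, and it equals $p$ when $|p|=2\delta$. By Brouwer's theorem, every $x$ with $|x|<2\delta$ is attained at time $0$.

Let $j\to\infty$. We obtain an ancient solution with $\Pi h(0)=x$ and $\|h\|_{C^m_0}\le C_m\delta$. The strict inequality on the sphere shows that $|\Pi h|<2\delta$ throughout.

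Define $\Theta(x)=h(0)$ for $|x|<2\delta$. Lemma~\ref{lem:cone} shows that $\Theta$ is well defined and Lipschitz, and hence that it is equivariant with $\Theta(0)=0$. It also shows that every small ancient solution with $|\Pi h|<2\delta$ satisfies $h=\Theta(\Pi h)$ at every time. The projection $\Pi h$ then solves an autonomous equation that differs from $\dot x=Lx$ by a term with Lipschitz constant $C\sqrt\delta$.

The term $T_\delta$ vanishes over $\overline{\mathbb B}$. This proves (iii) and the first part of (i), and (ii) follows from uniqueness for Lipschitz ordinary differential equations. Finally, apply \eqref{eq:cone} to difference quotients in time. This gives $\cE(E(h)_-)\le\ell|\Pi E(h)|^2$ for $h=\Theta(x)$ with $x\in\overline{\mathbb B}$, which completes (i).
\end{proof}

The next lemma says that the graph of $\Theta$ is a slice for the diffeomorphism group.

\begin{Lemma}\label{lem:slice}
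Let $h,h'$ be solutions of \eqref{eq:flow} on $(-\infty,0]$ with sufficiently small $C^0$ norms. Suppose that $\hg+h'(0)=\phi^*(\hg+h(0))$ for a diffeomorphism $\phi$. Then $\phi\in G$, and $h'(\tau)=\phi^*h(\tau)$ for all $\tau\le0$.
\end{Lemma}
\begin{proof}
Once $\phi\in G$, the second assertion follows from Proposition~\ref{prop:manifold}. Suppose the first fails for a sequence $h_i,h_i',\phi_i$ whose $C^0$ norms tend to zero. By Lemma~\ref{lem:pointwise}, all their derivatives tend to zero as well.

Fix $p\in M$. The scalar curvature of $\hg$ is positive at $p$ and tends to zero at infinity, so $\phi_i^{\pm1}(p)$ stays bounded. A subsequence of $\phi_i$ therefore converges locally smoothly to an element of $G$.

Fix a complement $\mathfrak m$ of $\{(K(p),\nabla K(p)):K\in\mathfrak g\}$ in $T_pM\oplus\operatorname{End}T_pM$. Compose $\phi_i$ with suitable elements of $G$, and replace $h_i$ by the corresponding pullbacks. By the inverse function theorem on one-jets, we may then assume that $\phi_i=\exp\xi_i$ on compact sets, where $\xi_i\to0$ and $(\xi_i(p),\nabla\xi_i(p))\in\mathfrak m$. Put
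\[
 u_i=h_i'-h_i,\qquad d_i=|\xi_i(p)|+|\nabla\xi_i(p)|+|\Pi u_i(0)| .
\]
If $d_i=0$, then $u_i(0)=0$ by \eqref{eq:cone}. In that case $\phi_i$ is an isometry with the one-jet of the identity, so $\phi_i=\mathrm{id}\in G$. Hence $d_i>0$.

Lemma~\ref{lem:cone} gives $\|u_i\|_{H^1}\le Cd_i$ on $[-1,0]$. By interior estimates for the linear equation of $u_i$, a subsequence of $u_i(0)/d_i$ converges locally smoothly to a tensor $u$. The constants $\ell$ in \eqref{eq:cone} tend to zero, so $u\in H_+\oplus H_0$ and $\Pi u_i(0)/d_i\to u$.

The isometry $\phi_i$ carries one Levi-Civita connection to the other. On each compact set this gives
\[
 |\nabla^2\xi_i|\le C\bigl(|\xi_i|+|\nabla\xi_i|+|u_i(0)|+|\nabla u_i(0)|\bigr),
\]
together with the differentiated inequalities. Integrating along geodesics from $p$, we find that a subsequence of $\xi_i/d_i$ converges to a field $\xi$ with $\Lie_\xi\hg=u$.

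This equation implies $|\nabla^2\xi|\le C(|\xi|+|\nabla u|)$, so $\xi$ and $\nabla\xi$ grow at most exponentially. Thus $\xi\in H^1$ and $u\in\cS\cap\cS^\perp=0$. Now $\xi$ is a Killing field whose one-jet lies in $\mathfrak m$, so $\xi=0$. This contradicts $|\xi(p)|+|\nabla\xi(p)|+\|u\|=1$.
\end{proof}

\section{Uniqueness and classification}\label{sec:proofs}

\subsection{From solutions to ancient flows}

Transport a conjugate heat kernel to the gauge of \eqref{eq:flow}. Since $\Delta_g=g^{ab}\nabla_a\nabla_b-W$ on functions, a time-independent function $w$ satisfies
\begin{equation}\label{eq:mass}
 \frac{\dd}{\dd\tau}\int w\,\dd\nu=\int(Yw-\Delta_gw)\,\dd\nu
 =\int\bigl(Xw+Zw-g^{ab}\nabla_a\nabla_bw\bigr)\dd\nu .
\end{equation}

\begin{Lemma}\label{lem:converse}
Let $h$ be an ancient solution of \eqref{eq:flow} that tends uniformly to zero as $\tau\to-\infty$. Then the associated Ricci flow has bounded Nash entropy, and all its tangent flows at infinity are generated by $(M,\hg,\hf)$.
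\end{Lemma}
\begin{proof}
The field $Y$ grows at most linearly, so the associated flow is defined and complete. Its rescaled slices have uniformly bounded geometry. Local parabolic estimates therefore bound the rescaled kernel densities from above for $\tau\ll0$, and this bounds the Nash entropy from below.

The kernel has Gaussian tails, so we may take $w=F$ in \eqref{eq:mass}. For $m=\int F\,\dd\nu$ this gives $m'\ge m-C$. Hence $m$ stays bounded as $\tau\to-\infty$, and the measures are tight.

By Lemma~\ref{lem:soliton}, every limit of these measures is given by a normalized soliton potential for $\hg$. It must be $\hat\nu$.
\end{proof}

\subsection{From ancient flows to solutions}

\begin{Proposition}\label{prop:gauge}
Suppose that $(N,g(t))$ emerges from $\hg$. For every small $\epsilon>0$ there are a time $\tau_\epsilon$, a solution $h$ of \eqref{eq:flow} on $(-\infty,\tau_\epsilon]$ with $|h|\le C\epsilon$, and diffeomorphisms $\Psi_\tau:M\to N$ such that
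\begin{equation}\label{eq:Psi}
 \hg+h(\tau)=e^\tau\Psi_\tau^*g(-e^{-\tau}),\qquad \partial_\tau\Psi_\tau=-\dd\Psi_\tau(Y).
\end{equation}
\end{Proposition}

\begin{proof}
Take $t_j$ and $\iota_j$ from \eqref{eq:emerge}, and put $\tau_j=-\log|t_j|$. Fix $\tau_*$ with $t_*=-e^{-\tau_*}<t_0$.

\emph{Step 1: gluing.} For $-1\le s\le t_*/|t_j|$, put $g_j(s)=|t_j|^{-1}\iota_j^*g(|t_j|s)$. Fix a large $R$ and consider the annulus $\{R\le\rho\le2R\}$.

For large $j$, pseudolocality applies at scale $cR$ around each point of the annulus. Since the time interval has length less than one, it applies on the whole interval. The initial derivatives of curvature are bounded as well, so Shi's local estimates give $|\nabla^k\Rm_{g_j(s)}|\le C_kR^{-2}$ there. Consequently $g_j(s)-\hg(s)$ and its first two time derivatives are $O(R^{-2})+o(1)$ on the annulus, in every $C^k$ norm, as $j\to\infty$.

Let $\vartheta$ be a cutoff equal to one on $(-\infty,1]$ and to zero on $[2,\infty)$. Choose $R_j\to\infty$ slowly, and define complete metrics on $M$ by
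\[
 \tilde g_j(s)=\hg(s)+\vartheta(\rho/R_j)\bigl(g_j(s)-\hg(s)\bigr).
\]
Then $\tilde g_j(-1)\to\hg$ in every $C^k$ norm. The error $\partial_s\tilde g_j+2\Ric_{\tilde g_j}$ is supported in the annulus. It tends to zero there in every $C^k$ norm, together with its time derivative, uniformly in $s$.

The rescaled metrics $\bar g_j(\tau)=e^{\tau-\tau_j}\tilde g_j(-e^{\tau_j-\tau})$ therefore satisfy
\begin{equation}\label{eq:error}
 \partial_\tau\bar g_j=\bar g_j-2\Ric_{\bar g_j}+\bar{\mathsf e}_j,\qquad
 |\nabla^k_{\bar g_j}\bar{\mathsf e}_j|_{\bar g_j}+|\nabla^k_{\bar g_j}\partial_\tau\bar{\mathsf e}_j|_{\bar g_j}\le o(1)\,e^{-(\tau-\tau_j)}
\end{equation}
on $[\tau_j,\tau_*]$, for each $k$.

\emph{Step 2: the gauge.} Solve the harmonic map heat flow with drift
\[
 \partial_\tau\varphi=\Delta_{\bar g_j,\hg}\varphi+(X+Z(h_j))\circ\varphi,\qquad
 \varphi_{\tau_j}=\mathrm{id},\qquad h_j=(\varphi^{-1})^*\bar g_j-\hg .
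\]
Short-time existence follows as at the beginning of Section~\ref{sec:parabolic}. The solution continues through diffeomorphisms while $h_j$ is small with bounded derivatives.

The tension field is $-W\circ\varphi$, so $\partial_\tau\varphi=Y\circ\varphi$. Hence $h_j$ solves \eqref{eq:forced} with $\delta=0$ and initial time $\tau_j$. By \eqref{eq:error}, each $D_m$ tends to zero as $j\to\infty$.

Since $Y\rho>0$ for large $\rho$, the map $\varphi_\tau$ sends $\{\rho\ge R_j\}$ into itself. Thus $\Psi_{j,\tau}=\iota_j\circ\varphi_\tau^{-1}$ embeds $\{\rho<R_j\}$ into $N$ and satisfies \eqref{eq:Psi} there.

Fix $w\in C_c^\infty(M,[0,1])$ with $\int w\,\dd\hat\nu>\frac12$, and put
\[
 m_j(\tau)=\int w\,\dd\bigl(\Psi_{j,\tau}^*\nu_t\bigr).
\]
Then $m_j(\tau_j)\to\int w\,\dd\hat\nu$, and $|m_j'|\le C$ by \eqref{eq:mass}. Let $\sigma_j\le\tau_*$ be the largest time before which the solution exists and
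\[
 |h_j|<\eta_0,\qquad \|h_j\|<\epsilon,\qquad m_j>\tfrac12 .
\]
For large $j$, Lemma~\ref{lem:pointwise} gives $\|h_j\|_{C^m}\le C_m\epsilon$ up to time $\sigma_j$. If $\sigma_j<\tau_*$, it follows that
\begin{equation}\label{eq:exit}
 \|h_j(\sigma_j)\|=\epsilon\qquad\text{or}\qquad m_j(\sigma_j)=\tfrac12 .
\end{equation}

\emph{Step 3: the times $\sigma_j$ are bounded below.} Suppose that $\sigma_j\to-\infty$ along a subsequence, with $\sigma_j-\tau_j\to T\in[0,\infty]$. We show first that a subsequence of $h_j(\sigma_j+\cdot)$ tends to zero. If $T<\infty$, this follows from \eqref{eq:Lip}, \eqref{eq:energy} and Gronwall's inequality, since the initial data and the errors tend to zero.

If $T=\infty$, a subsequence converges to an ancient solution $h_\infty$ of \eqref{eq:flow} with $|h_\infty|\le C\epsilon$. The convergence is locally smooth with uniform bounds, so it holds in every $H^k$. Because $m_j\ge\frac12$, Lemma~\ref{lem:soliton} shows that $g_\infty=\hg+h_\infty$ is a shrinker at each time $\tau<0$. If $f$ is its potential, then
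\[
 \partial_\tau g_\infty=\Lie_{\nabla^{g_\infty}f-Y}\,g_\infty .
\]
This vector field grows at most linearly, so all these slices are isometric.

Apply Lemma~\ref{lem:slice} to time translates of $h_\infty$. The tensors $h_\infty(\tau)$ lie in one $G$-orbit, so $\cJ$ is constant along $h_\infty$. By \eqref{eq:J}, the solution $h_\infty$ is stationary and $\cJ=0$ on it.

The function $\cJ$ of $h_j$ therefore tends to zero at time $\sigma_j$. It also tends to zero at time $\tau_j$. Estimate \eqref{eq:length} gives $\|h_j(\sigma_j)\|\to0$, and hence $h_\infty=0$.

In both cases the first alternative in \eqref{eq:exit} is impossible. If $T>0$, Lemma~\ref{lem:soliton} shows that the limit measures are multiples of $\hat\nu$. Each has mass one, as we now check.

The total mass of the limit is at most one and is constant in time, by \eqref{eq:mass} with $h=0$. Suppose that this mass were less than one. It is at least $\frac12$. So the measures $\nu_t$ would give masses bounded below to two sets whose rescaled distance tends to infinity. This contradicts Bamler's concentration inequality \cite{Bam1},
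\[
 \iint d_t^2\,\dd\nu_t\,\dd\nu_t\le H_n(t_0-t).
\]
Thus the limit is $\hat\nu$, and $|m_j'|\le C$ gives $m_j(\sigma_j)\to\int w\,\dd\hat\nu$. If $T=0$, the same conclusion follows directly from $|m_j'|\le C$. The second alternative in \eqref{eq:exit} is therefore impossible too.

\emph{Step 4: the limit.} Let $\tau_\epsilon$ be a lower bound for the $\sigma_j$. A subsequence of $h_j$ converges on $(-\infty,\tau_\epsilon]$ to a solution $h$ of \eqref{eq:flow} with $|h|\le C\epsilon$.

At each fixed time, $\Psi_{j,\tau}(\operatorname{supp}w)$ has $\nu_t$-mass at least $\frac12$, so it meets a fixed compact subset of $N$. Hence the isometric embeddings $\Psi_{j,\tau}$ subconverge to maps $\Psi_\tau$ satisfying \eqref{eq:Psi}.

Each $\Psi_\tau$ is a local isometry from a complete manifold, so it is a covering. It is injective because it is a local diffeomorphism and a locally smooth limit of embeddings.
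\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Fix a solution $h$ from Proposition~\ref{prop:gauge}. By Lemma~\ref{lem:slice}, the solutions obtained for smaller $\epsilon$ agree with $h$ at early times, up to $G$. Thus $h\to0$ uniformly as $\tau\to-\infty$. Lemma~\ref{lem:pointwise}(ii) gives the weighted convergence, and Lemma~\ref{lem:converse} identifies all tangent flows.

For the assertion about the cone, fix an early time and normalize it to $\tau=0$. On a smaller version of \eqref{eq:parball}, the unrescaled DeTurck metric and $\hg(t)$ both have time derivative $O(\rho(x)^{-2})$. Compare the times $t=-1$ and $t=-s\rho(x)^2$, where $s$ is small. We obtain
\[
 |h(x,0)|\le Cs+C\sup_M\bigl|h\bigl(\cdot,-\log(s\rho(x)^2)\bigr)\bigr| .
\]
Let $x\to\infty$ and then $s\to0$. This shows that $h(\cdot,0)$ tends to zero at infinity. By interpolation, so does each $\rho^k|\nabla^kh|$. Hence early slices are asymptotic to the cone of $\hg$.

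By pseudolocality and Shi's estimates, every later slice differs from an early one by $O(\rho^{-2})$, with the corresponding bounds on derivatives. It has the same cone.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Take $\mathbb B$, $\Theta$ and $\mathsf n$ from Proposition~\ref{prop:manifold}. Extend $\mathsf n$ to $H_+\oplus H_0$ by composing it with the radial retraction onto $\overline{\mathbb B}$, and set $V=L+\mathsf n$.

If $x\in\cU$, then $\Theta(x(\tau))$ solves \eqref{eq:flow} for $\tau\ll0$. It tends to zero in $H^1$, and hence uniformly by Lemma~\ref{lem:pointwise}. Lemma~\ref{lem:converse} proves (i).

The proof of Theorem~\ref{thm:unique} and Proposition~\ref{prop:manifold}(iii) show that every emerging flow arises in this way. Lemma~\ref{lem:slice} and equivariance determine when two of them are isometric. Parabolic rescaling is translation in $\tau$. This proves (ii).

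For (iii), recall that $L$ is positive on $H_+$ and zero on $H_0$, and that $\mathsf n$ has a small global Lipschitz constant. We apply the Lipschitz invariant manifold and foliation theorem \cite{CHT} to the time-reversed flow. It gives the following two objects.

First, there is an invariant graph $\{a+\mathsf c(a):a\in H_0\}$ through $0$, where $\mathsf c:H_0\to H_+$ has Lipschitz constant at most one. Second, there is a continuous foliation of $H_+\oplus H_0$ by graphs over $H_+$. Each leaf meets the first graph exactly once, and orbits starting on the same leaf approach each other exponentially as $\tau\to-\infty$.

Both objects are characterized by growth rates, so they are $G$-invariant. Set $V_0(a)=\Pi_0V(a+\mathsf c(a))$. A leaf lies in $\cU$ exactly when its base point $a$ lies in the unstable set $\cC$ of $V_0$. The leaf coordinates give a continuous bijection of $H_+\oplus H_0$, which is a homeomorphism by invariance of domain. Thus $\cU\cong H_+\times\cC$ equivariantly.

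For small $a$, put $h=\Theta(a+\mathsf c(a))$. Invariance of the graph and Proposition~\ref{prop:manifold}(i) give $\|E(h)\|\le4|V_0(a)|$. By Corollary~\ref{cor:gradient},
\[
 |V_0-2\nabla\cF|\le C\delta|V_0|\le\tfrac12|V_0| .
\]
Along orbits of $V_0$ near $0$, it follows that
\begin{equation}\label{eq:gradlike}
 \tfrac{\dd}{\dd\tau}\cF\ge\tfrac14|V_0|^2\ge c\,|V_0|\,|\nabla\cF| .
\end{equation}
A nonconstant orbit tending backward to $0$ thus has $\cF>\cF(0)$ at early times. Hence $\cC=\{0\}$ if $0$ is a local maximum.

Conversely, let $a_j\to0$ with $\cF(a_j)>\cF(0)$. By \eqref{eq:Loj} and \eqref{eq:gradlike}, while the forward orbit of $a_j$ stays near $0$ it satisfies
\[
 |a_j(\tau)|\le|a_j|+C\bigl(\cF(a_j(\tau))-\cF(0)\bigr)^\theta,\qquad
 \tfrac{\dd}{\dd\tau}\cF\ge c\,(\cF-\cF(0))^{2-2\theta}.
\]
So for a fixed small $s>0$, the orbit reaches the level $\cF(0)+s$ without leaving this neighborhood. The time required tends to infinity, because $0$ is a fixed point.

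Translate this time to zero and pass to a limit. We obtain a nonconstant ancient orbit with $\cF\ge\cF(0)$ and $|a|\le C(\cF-\cF(0))^\theta$. The differential inequality forces $\cF\to\cF(0)$ as $\tau\to-\infty$. Hence $a\to0$, and $\cC\ne\{0\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:liouville}]
Up to parabolic rescaling there are three time translates $\hg(t-T)$, distinguished by the sign of the singular time $T$.

Suppose that $H_+=\mathbb R\,\Ric_{\hg}$ and $\cC=\{0\}$. Then $\cU$ is a line on which $V$ vanishes only at $0$, so it consists of three orbits. By Theorem~\ref{thm:class}(ii), the three translates account for all of them.

Conversely, suppose that every emerging flow is a time translate. By Lemma~\ref{lem:slice}, the isometry group of an early slice of $g_x$ is the stabilizer of $x$ in $G$. For a translate, this closed subgroup is isomorphic to the compact Lie group $G$, so it equals $G$.

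Hence $\cU$ consists of exactly three orbits and has topological dimension one. If $\dim H_+\ge2$ or $\cC\ne\{0\}$, then $H_+\times\cC$ would contain a square. Thus $H_+=\mathbb R\,\Ric_{\hg}$, and $\cF$ has a local maximum at $0$.

For the four-dimensional FIK shrinker, Naff--Ozuch \cite{NO} prove that the nonnegative eigenspaces of $L$ are spanned by $\Ric_{\hg}$ and by Lie derivatives of $\hg$. Therefore $H_0=0$ and $H_+=\mathbb R\,\Ric_{\hg}$.
\end{proof}

\end{document}
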